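# The Green–Griffiths–Lang conjecture for families of curves over a simple abelian variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a projective manifold of general type fibred in curves over a simple abelian variety is Kobayashi hyperbolic modulo a proper algebraic subset. This proves the Green–Griffiths–Lang conjecture for these manifolds, in every dimension.

## 0. Introduction

Let $X$ be a complex projective manifold and $Y\subset X$ an algebraic subset. One says that $X$ is *hyperbolic modulo* $Y$ if no sequence of holomorphic discs $f_n:\mathbb D\to X$ satisfies $f_n(0)\to x\notin Y$ and $\|f_n'(0)\|\to\infty$. Every *entire curve*, that is, every non-constant holomorphic map $\mathbb C\to X$, then lies in $Y$.

Green and Griffiths [8] and Lang [12] conjectured that the entire curves of a manifold of general type lie in a proper algebraic subset. Lang also expects hyperbolicity modulo such a subset.

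Holomorphic 1-forms give the classical cases. The Bloch–Ochiai theorem (see [11]) makes entire curves degenerate when the irregularity exceeds the dimension. The conjecture is known when the Albanese map is generically finite, by Noguchi, Winkelmann and Yamanoi [14], Yamanoi [18], and Cadorel, Deng and Yamanoi [3]. Other methods treat surfaces with $c_1^2>c_2$ (McQuillan [13]) and, in large dimension, almost every hypersurface of degree at least $2N-2$ in $\mathbb P^N$ (Guo, Hou and Xie [9]).

The next case for the Albanese map is that of one-dimensional fibres, along which the 1-forms give no information. We settle it when the base is simple.

**Theorem.** *Let $X$ be a projective manifold of general type, with a morphism to a simple abelian variety whose general fibre over its image has dimension at most $1$. Then $X$ is hyperbolic modulo a proper algebraic subset.*

**Corollary.** *The Green–Griffiths–Lang conjecture holds for every manifold $X$ of general type whose Albanese variety is simple and whose Albanese image has dimension at least $\dim X-1$.*

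There is no assumption on Chern numbers, on genericity or on the singular fibres. For example, with $A$ simple, the theorem covers every double cover of $A\times\mathbb P^1$ branched along a smooth ample divisor of degree at least $6$ on $\mathbb P^1$. We do not treat non-simple bases: simplicity ensures that no line of the base lies in the discriminant.

The strategy comes from Duval's proof of an almost complex Green theorem [5]. He studies a curve through a projection that makes it almost a covering. The sheets form a normal family, and their limits propagate by an open and closed argument. Here the projection to the abelian variety is almost linear on most of the area of a large disc, so the limits of the sheets are *sections over lines*. We show that these sections propagate to finitely many hypersurfaces. A disc that follows one of them must drift away from it at a definite rate, and this contradicts Jensen's formula. Two difficulties appear from dimension $3$ on: a line may be dense only in a real subtorus, and the singular fibres along it may collide.

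Several other ideas are borrowed. The linear approximation is in the spirit of Wiman–Valiron theory. Entire curves over lines are central in the work of Xie and Yuan [16]. The auxiliary section in 1.a) follows Yamanoi [17], the positivity in 1.c) is a form of Wolpert's [15], and the affine bundle in 1.e) is Grauert's [7]. The half-plane argument in Section 2 comes from expansive dynamics [2].

## 1. Preliminaries

We write $D_R$ for the disc of radius $R$ centred at $0$, and $\Delta u(U)$ for the mass of the Laplacian of $u$ on $U$. Brody's lemma and Brody's criterion [11] are used freely. The Bloch–Ochiai theorem, together with [14] and Kawamata's theorem [10], gives the following.

**Fact 1.** *An entire curve in a simple abelian variety $A$ is Zariski dense. A normal irreducible variety that is finite over $A$ and contains an entire curve is an étale cover of $A$.*

Let $X\to A_0\to A$ be the Stein factorization of the morphism in the theorem. Its general fibre is a point or a curve of genus at least $2$. If $A_0$ contains no entire curve, it is hyperbolic, so discs in $X$ have equicontinuous projections. Brody's lemma then bounds their derivatives over the locus where the fibres are smooth and of this type, and the theorem follows. Otherwise $A_0$ is a simple abelian variety.

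So from now on $\pi:X\to A=V/\Lambda$ is surjective with connected fibres, and its general fibre is a curve of genus at least $2$. We fix an embedding $X\subset\mathbb P^N$.

### a) Punctures.

Let $S\subset A$ be a reduced hypersurface such that $\pi$ is smooth over $B=A\setminus S$, and put $X_B=\pi^{-1}(B)$. We are free to enlarge $S$. It is the zero set of a section $\sigma$ of an ample bundle $L$. Give $V$ the Hermitian norm for which the sections of $L^k$ are theta functions with pointwise norm $|\theta(x)|e^{-k\|x\|^2}$.

A *line* is a map $\ell(z)=a+zv$ from $\mathbb C$ to $A$, with $\|v\|=1$. Let $g$ be a holomorphic map from a plane domain to $A$. Its *punctures* are the zeros of $\sigma\circ g$. A *section over $g$* is a holomorphic map $s$ to $X$ with $\pi\circ s=g$.

Lines form a compact space, and each is Zariski dense. So for a non-zero section $\tau$ of $L^k$, the number of zeros of $\tau\circ\ell$ in a unit disc is bounded, and $\|\tau\circ\ell\|$ is bounded below at a given distance from these zeros. Both bounds are uniform in $\ell$, and they persist for maps close to a line.

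Given $\rho>0$, call a puncture *regular* if it is a simple zero and no other puncture lies at distance $\le\rho$.

**Fact 2.** *Let $\delta>0$. If $\rho$ is small, $R$ is large and $g$ is close enough to a line on $D_{2R}$, then $D_R$ contains at most $\delta R^2$ irregular punctures.*

*Proof.* By compactness and Rouché's theorem, it suffices to treat lines whose direction is near a given $v$. Let $q=\dim A$ and let $W\subset S$ be the set where $\partial_v\sigma$ vanishes. A component of $S$ tangent to $v$ would contain lines, so $\dim W\le q-2$.

Impose on $\tau\in H^0(A,L^k)$ the conditions $\partial_v^j\tau|_W=0$ for $j<\nu$. Given the preceding ones, each condition is the vanishing of a section of $L^k$ on $W$, and has codimension $O(k^{q-2})$. Hence some $\tau\ne0$ satisfies them with $\nu\ge ck^2$.

If $\rho$ is small and the direction of $\ell$ is near $v$, then $\tau\circ\ell$ has at least $\nu$ zeros within distance $1$ of each irregular puncture. Otherwise a limit would be a line of direction $v$, through a point of $W$, along which $\tau$ vanishes to order less than $\nu$. By Jensen's formula, $\tau\circ\ell$ has at most $CkR^2$ zeros in $D_{R+1}$ for large $R$, with $C$ independent of $k$. So there are at most $C'R^2/k$ irregular punctures, and we take $k$ large. $\square$

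### b) A potential.

We denote by $\lambda$ the Poincaré density of a hyperbolic plane domain, so that $\Delta\log\lambda=\lambda^2$.

**Lemma 3.** *After enlarging $S$, there are a smooth function $\psi$ on $X_B$, bounded above, and a constant $C$ such that holomorphic maps $g$ to $B$ and $f$ to $X_B$ satisfy*
$$\|g'\|\le C\lambda,\qquad \Delta(\psi\circ f)\ge\|f'\|^2-C\lambda^2 .$$

*Proof.* By stable reduction [4], there are a generically finite morphism $A'\to A$, with $A'$ projective, and a family of stable curves $X'\to A'$ that is generically the pull-back of $X$. Enlarge $S$ so that the preimage $B'$ of $B$ is étale over $B$, and so that the part $U'$ of $X'$ above it is $X_B\times_BB'$.

We may also arrange that $B'$ avoids $2N'+1$ hyperplanes in general position, for some embedding $A'\subset\mathbb P^{N'}$. Green's theorem (see [11]) then bounds the derivative of maps to $B'$ by $C\lambda$. This gives the first inequality.

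The same bound holds for maps to $U'$, in a Fubini–Study metric $\omega'$ of $X'$. If not, Brody's lemma gives an entire curve in a fibre of $X'$. Near a node, $X'$ has an equation $xy=t$, with $t\neq0$ on $B'$. By Hurwitz's theorem the entire curve avoids the nodes. This contradicts the stability of the fibre.

Let $x_i$ be the coordinates of $\mathbb P^N$, pulled back to $U'$. For large $j$, the bundle $\mathcal O_{X'}(j)\otimes\mathcal O_X(-1)$ on $U'$ is generated by finitely many sections $e_\alpha$. For large $l$, the sections $\sigma^le_\alpha x_i$ extend to $X'$. Thus $\psi'=\log\sum\|\sigma^le_\alpha x_i\|^2$ is bounded above, and $dd^c\psi'\ge\omega_X-C\omega'$, where $\omega_X$ is the pulled-back Fubini–Study form. Take for $\psi$ a multiple of the average of $\psi'$ over the fibres of $U'\to X_B$. $\square$

Let $f$ be a section over $g$, where $g$ does not map into $S$. Let $\lambda$ refer to the domain minus the punctures, and put
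$$P_f=\psi\circ f+C\log\big(\lambda\,\|\sigma\circ g\|\big).$$
Since $\lambda$ is at most twice the inverse of the distance to the boundary,
$$\lambda(z)\,\|\sigma\circ g(z)\|\le C\Big(\sup_{D(z,r)}\|g'\|+\frac1r\Big)\tag{1}$$
whenever $D(z,r)$ lies in the domain. So $P_f$ is bounded above near the punctures, and the inequality
$$\Delta P_f\ge\|f'\|^2-C\|g'\|^2\tag{2}$$
holds across them. Over lines, $P_f$ is uniformly bounded above, and it is uniformly bounded below at a given distance from the punctures.

By (2), a section defined only off the punctures has finite area near them, so it extends. By Brody's lemma, if $g_n\to g$, then sections over $g_n$ have a subsequence converging locally uniformly off the punctures of $g$. The limit is a section over $g$.

### c) A distance along the fibres.

The universal cover $\widetilde X$ of $X_B$ is fibred in discs over the universal cover of $B$. We use Bers' simultaneous uniformization [1] in the following form.

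*Any isomorphism from a fibre of $\widetilde X$ to $\mathbb D$ extends to a holomorphic function $\iota$ on $\widetilde X$, injective on each fibre. The image $\Omega$ of a fibre is a Jordan domain whose exterior is the image of $\{|w|>1\}$ under a univalent map $\Phi(w)=w+O(1/w)$. The map $\Phi$ conjugates the Fuchsian group of the initial fibre to a Möbius group that acts on $\Omega$ as the covering group.*

By Koebe's theorem and the area theorem, $\Omega\subset D_2$ and $\Omega$ has area at most $\pi$, with equality only if $\Phi$ is the identity.

Let $\mathcal F$ be the set of all holomorphic maps $\widetilde X\to D_2$ whose Dirichlet integral on each fibre is at most $\pi$. For $x,y$ in the same fibre, put
$$d(x,y)=\sup_{\iota\in\mathcal F}|\iota(x)-\iota(y)|.$$
This is a distance on each fibre, invariant under the covering group and bounded by $4$. It is continuous by Montel's theorem, and $\log d$ is plurisubharmonic. By Bers' theorem and Schwarz's lemma, it lies between the pseudo-hyperbolic distance and four times that distance.

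For a vertical vector $\xi$, the quantity $\|\xi\|=\sup_{\mathcal F}|d\iota(\xi)|$ is the Poincaré norm, normalized as $|dw|/(1-|w|^2)$. For a Bers function $\iota$, the ratio $d(x,y)/|\iota(x)-\iota(y)|$ extends continuously to the diagonal, again by Montel's theorem. Its value there is the inverse of the conformal radius of $\Omega$ at $\iota(x)$.

Consider two sections over $g$. Off the punctures, the pairs of lifts of their values to one fibre of $\widetilde X$, modulo the covering group, form a covering space. A *link* is a continuous section of this covering space; along it, $d$ is a well-defined function. Two sections that are close enough over a compact subset of $B$ have a unique link there with $d$ small, and $d$ is then comparable to their distance in $X$. A link along a circle extends to the inside when the circle encloses a single puncture.

We call *variation* either of the following:

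- two distinct linked sections, with $u=\log d$;
- a section with a non-zero holomorphic vertical field $\xi$, defined off the punctures and bounded near them, with $u=\log\|\xi\|$.

In both cases $u$ is subharmonic, also across the punctures.

**Lemma 4.** *There are $R_1,\varepsilon_1,c_1>0$ with the following property. If $g$ is $\varepsilon_1$-close to a line on $D_{R_1}$, then every variation over $D_{R_1}$, with $d\le\varepsilon_1$ in the first case, satisfies $\Delta u(D_{R_1})\ge c_1$.*

*Proof.* Otherwise there are maps $g_n$ converging to a line $\ell$, and variations over larger and larger discs, such that the mass of $\Delta u_n$ tends to $0$. In the first case $d\to0$ as well.

Suppose that the fibres over $B$ are not all isomorphic. Since $\ell$ is Zariski dense, their modulus is non-constant along $\ell$. Work near a point $z_0$ that is not a puncture of $\ell$. Using the covering group, assume that the lifts $x_n$ of the first section converge at $z_0$ to a point $x$. Take a Bers function $\iota$ that maps the fibre of $x$ onto $\mathbb D$, with $\iota(x)=0$. After extraction $\iota\circ x_n$ converges, so $x_n$ converges near $z_0$ to a lift $x(z)$.

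Let $\varphi_n$ be the difference of the values of $\iota$ on the two lifts, or $d\iota(\xi_n)$. Then $u_n-\log|\varphi_n|$ converges uniformly near $z_0$ to $-\log r(z)$, where $r(z)$ is the conformal radius of $\Omega_z$ at $\iota(x(z))$. A zero of $\varphi_n$ would carry mass at least $2\pi$, so there is none, and $-\log r$ is harmonic. It is non-negative by the area bound, and it vanishes at $z_0$. Hence $r\equiv1$. So $\Phi$ is the identity near $z_0$ and the fibres there are isomorphic, a contradiction.

Suppose now that the fibres are all isomorphic to a curve $F$. Then $X_B=(B_1\times F)/\Gamma$, where $B_1\to B$ is Galois with group $\Gamma\subset\operatorname{Aut}F$. The normalization $A_1$ of $A$ in $B_1$ is ramified over $A$, because $X$ is of general type. By Fact 1, $\ell$ does not lift to $A_1$, so one of its punctures has non-trivial monodromy. Then so does a nearby puncture $p$ of $g_n$, say $\gamma\in\Gamma$, of order $e$.

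In the coordinate $t=(z-p)^{1/e}$, a section is an equivariant map to $F$. It extends to $t=0$, where its value is a fixed point of $\gamma$. The lifts of these fixed points to the universal cover of $F$ are uniformly separated, so two linked sections with $d$ small have $d=O(|t|)$. Likewise a bounded field extends to $t=0$, and vanishes there since $d\gamma\ne1$. Thus $\Delta u_n$ has an atom of mass at least $2\pi/|\Gamma|$, a contradiction. $\square$

### d) Flux.

Links need not extend across colliding punctures. Fact 2 allows us to ignore these.

**Proposition 5.** *Let $C_1,k_1\ge1$ and $\eta=1/(100k_1)$. There are $R,\varepsilon,c>0$, $\rho\in(0,\eta]$ and a compact set $K\subset B$ with the following property.*

*Let $g$ be $\varepsilon$-close to a line on $D_{2R}$. Let $E$ be a set that contains the punctures in $D_{R+1}$ and has at most $k_1$ points in any unit disc. Suppose we are given one of the following:*

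*(i) two distinct sections over $g$ that are $\varepsilon$-close on $g^{-1}(K)$, with $u=\log d$;*

*(ii) a section and a non-zero vertical field $\xi$, meromorphic off the punctures, such that $u=\log\|\xi\|$ is locally bounded above at distance $>\eta/2$ from the irregular punctures.*

*If $\Delta\Psi\ge-C_1$ on $D_{R+1}$, and $|\Psi-u|\le C_1$ at the points of $D_R$ at distance $\ge\eta$ from $E$, then $\Delta\Psi(D_R)\ge cR^2$.*

*Proof.* Let $\delta>0$, and take $\rho\le\eta$, $R$ and $\varepsilon$ as in Fact 2. Let $K$ contain the images of the points of $D_{R+1}$ at distance $\ge\rho/3$ from the punctures. In case (i), for small $\varepsilon$, the sections are linked at these points with $d\le\varepsilon_1$. The link extends across the regular punctures, with the same bound by the maximum principle. So in both cases we have a variation at distance $>\eta/2$ from the irregular punctures.

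The components of the $3\eta$-neighbourhood of $E$ have diameter less than $1/2$. Add to $D_{R-1}$ those that meet it, then remove those that contain an irregular puncture. Let $\chi$ be the indicator function of the result, mollified at scale $\eta$. It is supported in $D_R$, it is locally constant within distance $2\eta$ of $E$, and it vanishes within that distance of the irregular punctures. Moreover $|\Delta\chi|\le C$, and $\chi=1$ on $D_R$ outside a set of area $O(R+\delta R^2)$. Therefore
$$\Delta\Psi(D_R)\ge\int\Psi\,\Delta\chi-O(R+\delta R^2)\ge\int\chi\,\Delta u-O(R+\delta R^2).$$
The set $\{\chi=1\}$ contains $c'R^2-O(R+\delta R^2)$ disjoint discs of radius $R_1$, and each carries mass at least $c_1$ by Lemma 4. The constants do not depend on $\delta$ or $R$. Take $\delta$ small, then $R$ large. $\square$

**Remark 6.** A function $\Psi\not\equiv-\infty$ that is bounded above cannot satisfy this conclusion on all discs of radius $R$ in a half-plane. Indeed its average over these discs would be finite and bounded above, with Laplacian at least $c/\pi$, on a half-plane $\{y>0\}$. The maximum principle on $\{0<y<h\}$ bounds this average by $\sup\Psi-cy(h-y)/2\pi$, which tends to $-\infty$ with $h$.

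### e) Coordinates.

Fix a direction $v$ and let $J=\{\xi\in TX: d\pi(\xi)=v\}$. The derivative $s'$ of a section over a line of direction $v$ takes its values in $J$.

**Fact 7.** *If such a section $s$ is Zariski dense in $X$, there is a regular section $\Theta$ of $\mathcal O_X(-1)\otimes\pi^*L^k$ on $J$, for some $k$, with $\Theta(s')\not\equiv0$.*

*Proof.* Over the generic point of $A$, the variety $J$ is a torsor under the tangent bundle of the fibre $F$.

If the torsor is non-trivial, it is affine. Indeed a non-split extension of $K_F$ by $\mathcal O_F$ is ample [6], and $J$ is the complement of an ample divisor in its projectivization. So $\mathcal O(-1)$ is generated by sections on $J$.

If the torsor is trivial, the modulus is constant along lines, so the family is isotrivial. The sections of $K_F^j\otimes\mathcal O(-1)$, for large $j$, then generate $\mathcal O(-1)$ off the horizontal section of $J$. Now $s$ is not horizontal, since it is Zariski dense.

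In both cases, clear denominators with a section of $L^k$. $\square$

For any section $s$ over a line $\ell$ of direction $v$, put
$$\theta_s=\Theta(s')\,\big(x_0(s),\dots,x_N(s)\big).$$
This is a holomorphic section of $\ell^*L^k\otimes\mathbb C^{N+1}$, and $s=[\theta_s]$ unless $\theta_s\equiv0$. By normality off the punctures and the maximum principle around them, $\theta_s$ is uniformly bounded. For the same reason, convergence of sections off the punctures implies locally uniform convergence of the $\theta_s$ everywhere.

## 2. Proof

The theorem reduces to a description of the sections over lines.

**Geometric lemma.** *There are finitely many étale covers $A_j\to A$ and rational maps $\sigma_j:A_j\dashrightarrow X$ over $A$, regular above $B$, such that every section over a line is the composite of some $\sigma_j$ with a lift of the line to $A_j$.*

We first deduce the theorem from it. Let $Z$ be the union of the closures of the images of the $\sigma_j$, and $\sigma_Z$ its defining section. Enlarge $S$ so that $Z$ is étale over $B$. We claim that $X$ is hyperbolic modulo $Z\cup\pi^{-1}(S)$.

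Suppose that $f_n(0)$ tends to a point outside this set and that $\|f_n'(0)\|\to\infty$. Drop the index $n$, lift $g=\pi\circ f$ to $h:\mathbb D\to V$, and put
$$T(r)=\int\log^+\frac r{|z|}\,\|h'\|^2=\frac14\int_0^{2\pi}\|h(re^{i\vartheta})-h(0)\|^2d\vartheta .$$
We have $T(1/2)\to\infty$. Otherwise, along a subsequence, $g$ would be equicontinuous near $0$ and $f'(0)$ would be bounded.

Borel's growth lemma gives $r\in[1/2,3/4]$ such that $T=T(r)$ and $\delta=(\log T)^{-2}$ satisfy $T(r+\delta)\le2T$. By Cauchy's estimates,
$$\|h'\|+\|h''\|\le C\delta^{-3}\sqrt T\quad\text{on }D_{r+\delta/2}.\tag{3}$$

Put $\tau=T^{-1/4}$ and $G=\{z\in D_r:\|h'(z)\|\ge T^{1/3}\}$. The complement of $G$ contributes $O(T^{2/3})$ to $T$. Replacing $|z|$ by $|z|+\tau$ in the weight changes $T$ by $O(\tau\sup_{D_r}\|h'\|^2)=o(T)$. Hence
$$\int_G\log^+\frac r{|z|+\tau}\,\|h'\|^2=(1-o(1))\,T.\tag{4}$$

For $z\in G$, (3) shows that $h'$ differs from $h'(z)$ by $o(\|h'(z)\|)$ on $D(z,\tau)$. In the coordinate $\zeta$ given by $z+\zeta/\|h'(z)\|$, this disc has radius at least $T^{1/12}$. So in this coordinate, along any sequence of points of $G$, a subsequence of $g$ converges to a line and $f$ converges to a section over it.

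Apply the geometric lemma to these limits. Given $R$, $\varepsilon$ and $K$, for large $n$ and every $z\in G$, the map $g$ is $\varepsilon$-close to a line on $\{|\zeta|<2R\}$. Moreover $f$ is $\varepsilon$-close there, over $K$, to a section over $g$ contained in $Z$. This section differs from $f$, since $f(0)\notin Z$.

Consider
$$\Psi=\log\|\sigma_Z\circ f\|+C_2P_f .$$
By (2), for a large constant $C_2$ there is $C_3$ such that $\mu=\Delta\Psi+C_3\|h'\|^2$ is a positive measure. In the coordinate $\zeta$, at a given distance from the punctures, the Poincaré density is bounded above and below. There $\|\sigma_Z\circ f\|$ is comparable to the distance $d$ between the two sections. So $\Psi-\log d$ is bounded there, up to an additive constant, with a bound independent of $R$.

Proposition 5 therefore applies. With $D^z=D(z,R/\|h'(z)\|)$, it gives
$$\mu(D^z)\ge\big(C_3+c/\pi-o(1)\big)\,\pi R^2\qquad(z\in G).$$
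Integrate this against $\|h'(z)\|^2$ over $G\cap D_t$. For a given point, the set of $z\in G$ such that $D^z$ contains it has $\|h'\|^2$-measure at most $(1+o(1))\pi R^2$. Thus
$$\mu(D_{t+\tau})\ge\big(C_3+c/\pi-o(1)\big)\int_{G\cap D_t}\|h'\|^2 .$$
Integrating against $dt/(t+\tau)$ and using (4), we get
$$\int_0^r\Delta\Psi(D_t)\,\frac{dt}t\ge\big(c/\pi-o(1)\big)\,T .$$

By Jensen's formula the left side equals $\int_0^{2\pi}\Psi(re^{i\vartheta})\,d\vartheta-2\pi\Psi(0)$. Now $\Psi(0)$ is bounded below, because $\lambda(0)\ge2$ and $f(0)$ stays away from $Z\cup\pi^{-1}(S)$. By (1) and (3), $\Psi\le O(\log T)$ on the circle. This is a contradiction. $\square$

*Proof of the geometric lemma.* Fix $v$. Let $M$ be the set of sections over lines of direction $v$, with the metric
$$\operatorname{dist}(a,a_1)+\int_{\mathbb C}\operatorname{dist}(s,s_1)\,e^{-|z|},$$
where $a=\pi(s(0))$ and $a_1=\pi(s_1(0))$ are the *base points*. By 1.b), $M$ is compact, and convergence in $M$ means locally uniform convergence off the punctures. The group $\mathbb C$ acts on $M$ by translation.

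*The projection $M\to A$ is locally injective.* Let $s\ne s_1$ be sections over the same line, and use the chordal distance of $\mathbb P^N$. For large $C$, the function
$$\Psi=\log\operatorname{dist}(s,s_1)+C(P_s+P_{s_1})$$
is bounded above and its Laplacian is bounded below, by (2). Where the sections are close, it differs from $\log d$ by a bounded amount at a given distance from the punctures. By Proposition 5 and Remark 6, there are $\varepsilon$ and $K$ such that $s$ and $s_1$ cannot be $\varepsilon$-close over $K$ throughout a half-plane.

Suppose that pairs of distinct sections, each pair over one line, converge to the same limit. Let $K'\subset B$ be a compact neighbourhood of $K$. Let $z_n$ be a point of least modulus above $K'$ where the $n$-th pair is at distance $\ge\varepsilon$. Then $|z_n|\to\infty$. Translate by $z_n$ and pass to a limit. We obtain two sections over one line that differ at $0$ and are $\varepsilon$-close over $K$ on a half-plane. This was just excluded.

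By compactness and connectedness, local injectivity has the following consequence.

$(*)$ *Two paths in $M$ that start close enough, and whose projections stay close enough, remain uniformly as close as we wish.*

*Algebraic sections.* Suppose that $s\in M$ is not Zariski dense. Its Zariski closure is generically finite over $A$. By Fact 1 it is the image of a rational map $\sigma_1$ from an étale cover $A_1$ of $A$. This map is regular above $B$, as the fibres there contain no rational curve. Composing $\sigma_1$ with the lines of direction $v$ in $A_1$ gives a compact subset of $M$ containing $s$. By local injectivity, this subset is also open.

So the set $M'$ of Zariski dense sections is compact and invariant, and it contains every connected set that meets it. It suffices to prove that $M'$ is empty for every $v$. Indeed each $\sigma_j$ contributes an open subset of $M$ for one fixed $v$. These subsets are disjoint and cover $M$, so they are finite in number.

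We need the following deformation property.

**Analytic lemma.** *Let $m\in M'$ have base point $a$, and let $w\ne0$ be orthogonal to $v$. Suppose that $m$ is a limit of points $m_n\in M$ with base points $a+t_nw$, where $t_n\in\mathbb C^*$ tends to $0$. Then $m$ belongs to a continuous family of sections $s_t$ with base points $a+tw$, for $t$ in a disc around $0$. Off the punctures, $s_t(z)$ is holomorphic in $t$.*

We postpone its proof. Assume $M'\neq\emptyset$, and let $I$ be its image in $A$. The stabilizer of $I$ is a closed subgroup whose Lie algebra $\mathfrak h$ contains $\mathbb Cv$.

Take $a\in I$ and $w\in\mathfrak h$ orthogonal to $v$. The closed set $\{t\in\mathbb C:a+tw\in I\}$ contains $\mathbb R$. By the analytic lemma, its accumulation points form an open set, so it is all of $\mathbb C$. Thus $\mathfrak h$ is a complex subspace. Since $A$ is simple, $I=A$.

Cover $M'$ by finitely many compact sets on which the projection is injective. One of their images has an interior point $a_0$, so the projection has a continuous local inverse near $a_0$.

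Every ray from $a_0$ orthogonal to $v$ lifts to $M'$, starting along this inverse. Indeed a lift is uniformly continuous, by compactness and local injectivity, so it extends to the end of its interval. The analytic lemma then extends it further. By $(*)$, these lifts define a continuous map on $v^\perp$. Using the translations, we extend it to a continuous lift $\Sigma:V\to M'$ of $x\mapsto a_0+x$.

Such a lift is determined by its value at $0$, and the fibres of $M\to A$ are finite. So $\Sigma$ is periodic under a subgroup $\Lambda_1\subset\Lambda$ of finite index.

The point $\Sigma(x)(0)\in X$ depends continuously on $x$ when $a_0+x\in B$. It is holomorphic along $v$. It is holomorphic along the directions orthogonal to $v$, by the analytic lemma and local injectivity. So it is holomorphic in $x$.

Choose $\Theta$ for $\Sigma(0)$ as in Fact 7. Then $\theta_{\Sigma(x)}(0)$ is a non-zero continuous section of $L^k\otimes\mathbb C^{N+1}$, pulled back to $V/\Lambda_1$. It is holomorphic off the preimage of $S$, hence everywhere. Therefore $\Sigma(x)(0)$ is a rational function of $x$, and $\Sigma(0)$ lies in a hypersurface. This contradicts $\Sigma(0)\in M'$. $\square$

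*Proof of the analytic lemma.* We use the following substitute for the implicit function theorem.

**Fact 8.** *Let $\mathcal E,\mathcal E'$ be Banach spaces, and $F$ a holomorphic map from a neighbourhood of $0$ in $\mathbb C\times\mathcal E$ to $\mathcal E'$, with $F(0,0)=0$. Suppose that $\mathcal L=\partial_yF(0,0)$ is bounded below. If $F(t_n,y_n)=0$, with $0\ne t_n\to0$ and $y_n\to0$, then $F(t,y(t))=0$ for a holomorphic germ $y(t)$ with $y(0)=0$.*

Near the origin we have $\|F(t,y)-F(t,y_1)\|\ge c\|y-y_1\|$. Suppose that a polynomial $Q$ of degree at most $j$, with $Q(0)=0$, satisfies $F(t,Q(t))=t^{j+1}b+O(t^{j+2})$. For $j=0$ we take $Q=0$. Then $y_n-Q(t_n)=O(t_n^{j+1})$, and
$$\mathcal L\big((y_n-Q(t_n))/t_n^{j+1}\big)\to-b .$$
The range of $\mathcal L$ is closed, so $b=-\mathcal Lc_{j+1}$ with $\|c_{j+1}\|\le C\|b\|$. Adding $c_{j+1}t^{j+1}$ to $Q$ continues the induction. Since $b$ is a Taylor coefficient of $F(t,Q(t))-\mathcal LQ(t)$, Cauchy's method of majorants shows that $\sum c_jt^j$ converges. This proves Fact 8.

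We now express the sections near $m$ as zeros of such a map. Write $s$ for the section $m$, and $\ell_t(z)=a+tw+zv$.

*Constants.* Let $M_0$ be the orbit closure of $m$. By $(*)$, $m$ lies in the orbit closure of every point of $M_0$. Choose $\Theta$ for $m$ as in Fact 7. Then $\theta$ does not vanish identically at any point of $M_0$.

For such a point, let $E$ consist of the punctures and the zeros of $\theta$. By compactness, $E$ has at most $k_1$ points in any unit disc, and $\|\theta\|$ is bounded below at a given distance from $E$, uniformly on $M_0$.

A holomorphic section $\varphi$ of $L^k\otimes\mathbb C^{N+1}$ along the line induces a meromorphic vector field $\xi$ along $[\theta]$, whose Fubini–Study norm is $\|\theta\wedge\varphi\|/\|\theta\|^2$. So there is $C_1$, independent of the point of $M_0$ and of $\varphi$, with the following property. When $\xi$ is non-zero and tangent to the fibres of $X$, the function $\Psi=\log\|\theta\wedge\varphi\|$ satisfies the two inequalities required in Proposition 5. Let $\eta$ and $\rho$ be given by that proposition.

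*Discs.* To each point $z_0$ at distance $>\eta/2$ from the irregular punctures of $\ell_0$, attach a disc $D(p,r)$ as follows.

- If $z_0$ is within $\rho/8$ of a regular puncture, take that puncture as $p$, and $r\in[\rho/4,\rho/2]$.
- Otherwise take $p=z_0$ and $r\in[\rho/32,\rho/16]$.

Choose $r$ so that the boundary circle is at a uniform distance from $E$. In the first case the puncture persists as a puncture $p(t)$ of $\ell_t$, holomorphic in $t$ on a uniform disc, and we put $e(\zeta)=\exp\frac{\zeta-1}{\zeta+1}$. In the second case we put $p(t)=p$ and $e(\zeta)=\zeta$. In both cases, $\zeta\mapsto p(t)+re(\zeta)$ is the universal covering by $\mathbb D$ of $D(p(t),r)$ minus its punctures.

*Equations.* Let $\mathcal E$ be the Banach space of entire maps $\theta:\mathbb C\to\mathbb C^{N+1}$ with
$$\sup_z|\theta(z)|\,e^{-k\|a+zv\|^2}<\infty .$$
As $w\perp v$, the difference $\|a+tw+zv\|^2-\|a+zv\|^2$ does not depend on $z$. So $\mathcal E$ is also the space of bounded sections along each $\ell_t$. For the same reason, parallel transport from $\ell_0$ to $\ell_t$ is multiplication by a constant near $1$. By $(*)$ and 1.e), it follows that $\theta_{m_n}\to\theta_s$ in $\mathcal E$.

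Above $B$, the variety $J$ is a submanifold of $B\times T\mathbb P^N$, submersive over $B$. Along our circles, $s'$ stays in a compact part of it. Cover that part by finitely many local holomorphic retractions onto $J$ that preserve the projection to $B$. Assign one of them to each point of each circle, in a piecewise constant way.

For $(t,\theta)$ near $(0,\theta_s)$ and $z$ near a point of a circle, retract the pair $(\ell_t(z),[\theta]'(z))$. This gives a vector $j(z)\in J$ at a point $y(z)\in X$. For each disc we impose
$$\theta(z)=\Theta(j(z))\,\big(x_0(y(z)),\dots,x_N(y(z))\big)\qquad(|z-p|=r),\tag{5}$$
$$\int_{|\zeta|=1}\iota\big(\tilde y(\zeta)\big)\,\zeta^l\,d\zeta=0\qquad(\iota\in\mathcal F,\ l\ge0).\tag{6}$$
Here $\tilde y(\zeta)$ is the lift of $y(p(t)+re(\zeta))$ that lies near a fixed continuous lift of $s(p+re(\zeta))$. After multiplying (5) by $e^{-k\|a+zv\|^2}$, these equations define a bounded holomorphic map $F$ from a neighbourhood of $(0,\theta_s)$ to a space $\ell^\infty$.

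For large $n$, the pair $(t_n,\theta_{m_n})$ is a zero of $F$, and so is $(0,\theta_s)$. Indeed (5) is the definition of $\theta$, and (6) holds because $\iota\circ\tilde y$ extends to a bounded holomorphic function on $\mathbb D$. Conversely, by (5) and the identity theorem, a zero $(t,\theta)$ of $F$ defines a section $[\theta]$ over $\ell_t$. By Fact 8, it only remains to show that $\mathcal L=\partial_\theta F(0,\theta_s)$ is bounded below.

*The linear estimate.* Suppose that $\|\varphi_n\|=1$ and $\mathcal L\varphi_n\to0$. Translate to a point where the pointwise norm of $\varphi_n$ is at least $1/2$, and extract a limit. We obtain a point of $M_0$, with coordinates $\theta$, and a bounded holomorphic section $\varphi\ne0$ along its line. Let $\xi$ be the field induced by $\varphi$.

A limit of irregular punctures is irregular. So each point at distance $>\eta/2$ from the irregular punctures of the limit line lies inside a limit of our discs. On that disc $\varphi$ satisfies the linearized equations. For (6) this follows by dominated convergence, the lifts being normalized by the covering group, which preserves $\mathcal F$.

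By (5), $\varphi$ is tangent to the cones over the fibres along the circle, hence everywhere off the punctures. So $\xi$ is a vertical field. It is non-zero: the right side of (5) depends only on $[\theta]$, so $\xi\equiv0$ would force $\varphi=0$ on the circle.

By (6), the restriction of $d\iota(\xi)$ to $|\zeta|=1$ is the boundary value of a holomorphic function on $\mathbb D$, bounded by the maximum of $\|\xi\|$ on the circle. This function agrees with $d\iota(\xi)$ along an arc, hence throughout $\mathbb D$. Taking the supremum over $\iota\in\mathcal F$ shows that $\|\xi\|$ is bounded on the disc.

We are thus in case (ii) of Proposition 5, on every disc of the limit line. But $\Psi=\log\|\theta\wedge\varphi\|$ is bounded above, which contradicts Remark 6. $\square$
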